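# Gevrey-1 solutions of analytic differential equations are resurgent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Loday-Richaud and Remy proved that formal solutions of linear differential systems of single level one are summable-resurgent. They also described the singularities of the Borel transform and used them to express the Stokes phenomenon. We extend these results to nonlinear systems, with no genericity assumption. For resurgence itself we remove all hypotheses on the levels: every Gevrey-1 solution of a nontrivial analytic differential or differential-difference equation is resurgent.

## 1. Introduction

Put $\partial=x^2\,d/dx$. The Borel transform of $f=\sum f_kx^k$ is $\hat f(\xi)=\sum_{k\ge1}f_k\xi^{k-1}/(k-1)!$. The series $f$ is *Gevrey-1* if $\hat f$ converges. It is *resurgent* [KS] if, in addition, for each $L$ there is a finite set such that $\hat f$ continues analytically along every Lipschitz path of length $<L$ that starts at $0$ and then avoids this set.

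For an entire function $p$, the operator $p(\partial)$ multiplies $\hat f$ by $p(\xi)$. In the variable $z=1/x$, the operator $e^{c\partial}$ is the shift $z\mapsto z-c$.

### Known results

Écalle [E] created the theory and asserted resurgence for broad classes of equations; see [K1, KS] on the need for detailed proofs. The strongest proved results I know are the following.

* **Linear systems.** For single level one, Loday-Richaud and Remy [LR] prove resurgence, exponential growth on all sheets, a description of all singularities by powers and logarithms, and a connection-to-Stokes formula. Remy extended this to any single level [R1] and to the highest level of some multi-level systems [R2].
* **Nonlinear, nonresonant systems.** For $\partial y=F(x,y)$, Costin [C] describes the singularities and the Stokes phenomenon under nonresonance conditions on the eigenvalues of $\Lambda=\partial_yF(0,0)$. Related resurgence relations are in [BK].
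* **Nonlinear systems with $\Lambda$ invertible.** Kamimoto [K1], building on [KS], proves resurgence and locates the singular points, also for analogous difference equations. That theorem gives neither the nature of the singularities nor exponential growth. See [K2] for transseries.

### New results

Let $s=x^{1/q}$ with $q\ge1$ an integer. A *differential-difference operator* is a finite sum of terms $a(s)\partial^je^{c\partial}$, with $a$ meromorphic at $0$.

**Theorem 1.** *Let $T_1,\dots,T_l$ be differential-difference operators, linearly independent over the meromorphic germs. Let $y=\sum_{r=0}^{q-1}s^ry_r(x)\in\mathbb C[[s]]$ satisfy $T_iy\in\mathbb C[[s]]$ and*
$$F(s,T_1y,\dots,T_ly)=0,$$
*where $F\not\equiv0$ is holomorphic near $(0,(Ty)(0))$. If the series $y_r$ are Gevrey-1, they are resurgent.*

In particular, **a differentially algebraic power series is resurgent if and only if it is Gevrey-1.** More generally, let $\sum a_jt^j$ solve any nontrivial analytic ODE, with $|a_j|\le C^{j+1}\Gamma(1+j/k)$ for a rational $k>0$. Then Theorem 1 applies in the variable $x=t^k$.

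Theorem 1 follows from a more precise result on systems
$$P(\partial)y=x\,G\big(x,Q(\partial)y\big),\qquad y\in x\,\mathbb C[[x]]^n.\tag{1}$$
Here $P$ is an entire $n\times n$ matrix with $\det P\not\equiv0$, and $Q$ is an entire $m\times n$ matrix whose first $n$ rows form the identity. The map $G(x,u)$ is holomorphic near a closed polydisc $\mathbb D\subset\mathbb C^{1+m}$ of radius $r_0$ centred at $0$.

Call the zeros of $\det P$ *roots*. Let $\rho$ be the least modulus of a nonzero root, with $\rho=1$ if there is none. Put $\|\lambda\|=\max(|\lambda|,\rho)$ and define the finite set
$$\Omega_L=\Big\{\lambda_1+\dots+\lambda_k:\ k\ge0,\ \lambda_i\text{ roots},\ \sum\|\lambda_i\|\le L\Big\}.$$
We use two optional hypotheses.

* **(R)** There are finitely many roots, and $QP^{-1}$ is bounded near infinity.
* **(S)** All poles of $P^{-1}$ are simple.

Under (S), each root $\lambda$ defines an endomorphism of $\ker P(\lambda)$:
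$$B_\lambda=(\operatorname{Res}_\lambda P^{-1})\,\partial_uG(0,0)\,Q(\lambda).$$
Let $\Sigma_L(\omega)$ be the finite set of sums $\beta_1+\dots+\beta_k$ with $\beta_i\in\operatorname{Spec}B_{\lambda_i}$, taken over all representations $\omega=\sum\lambda_i$ with $\sum\|\lambda_i\|\le L$.

The *$+$ side* of a ray is the side of smaller arguments.

**Theorem 2.** *Let $y$ be a Gevrey-1 solution of (1). (Every formal solution is Gevrey-1 if $P^{-1}$ has at most a simple pole at $0$.)*

**(a) Resurgence.** *The germ $\hat y$ continues along every path of length $<L$ that starts at $0$ and then avoids $\Omega_L$.*

**(b) Growth on all sheets.** *Assume (R). Let $I$ be a compact arc of directions containing no argument of a nonzero root. There is $\tau$, independent of the sheet, with the following property. If $\varphi$ is any germ obtained in (a), at a point $\zeta$, then for all but finitely many $\theta\in I$ it extends to a sector with vertex $\zeta$ around the direction $\theta$, and is $O(e^{\tau|\xi|})$ there.*

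**(c) Singularities on all sheets.** *Assume (S). Take a path as in (a), except that it ends at $\omega\in\Omega_L$ along a straight segment. On that branch,*
$$\hat y(\omega+\xi)=h(\xi)+\sum_{\beta\in\Sigma_L(\omega)}\xi^{\beta-1}h_\beta(\xi,\log\xi),$$
*where $h$ is holomorphic at $0$ and the $h_\beta$ are polynomials in $\log\xi$ with coefficients holomorphic at $0$.*

**(d) Connection-to-Stokes formula.** *Assume (R) and (S). Let $d=e^{i\theta}\mathbb R_{\ge0}$. For $\omega\in d\setminus\{0\}$, expand at $\omega$ the branch of $\hat y$ on the $+$ side of $d$, with $\theta-\pi<\arg\xi<\theta$. Let $y_\omega$ be obtained from this expansion by the termwise substitution*
$$\xi^{\beta-1}\log^j\xi\ \longmapsto\ \frac{d^j}{d\beta^j}\Big(\frac{2\pi i\,e^{-i\pi\beta}}{\Gamma(1-\beta)}\,x^\beta\Big).\tag{2}$$
*Then $y_\omega=0$ unless $\omega$ is a sum of roots on $d$, and $y+\sum e^{-\omega/x}y_\omega$ solves (1) formally. For all $r<R$, as $x\to0$ on $d$, the lateral Borel sums satisfy*
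$$\mathcal S^+y-\mathcal S^-y=\sum_{\omega\in d,\ 0<|\omega|<R}e^{-\omega/x}\,\mathcal S^-y_\omega+O(e^{-r/|x|}).$$

### Comparison

Let $y=cx+O(x^2)$ solve $\partial y=F(x,y)$. The substitution $y=x(c+v)$ gives (1) for $v$, with $P=\xi-\Lambda$ and $Q=1$. Then (R) always holds, and (S) says that $\Lambda$ is diagonalizable. Zero eigenvalues, repeated eigenvalues and all resonances are allowed. The prepared systems of [LR] are the linear instance of this situation (see the remark in §7). For invertible $\Lambda$, part (a) recovers Kamimoto's theorem.

To my knowledge, Theorem 1, part (a) in this generality, and parts (b)–(d) for general resonant nonlinear systems are new. Part (c) also covers nonlinear systems with additional levels above one, and difference systems with $P=e^{-\xi}-A$ and $A$ diagonalizable.

Neither hypothesis can simply be dropped. The equation $y=x+x\partial y$ has $\hat y=e^{\xi^2/2}$. The equation $(\partial-1)^2y=x+xy$ has $\hat y=(\xi-1)^{-2}e^{\xi/(1-\xi)}$.

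### Method

We never deform convolution contours on a Riemann surface. We construct a filtered algebra containing $y$ and show, one ray at a time, that it is closed under Stokes jumps. Every branch of $\hat y$ is then a *finite* sum of translated first-sheet functions.

Several tools are borrowed. Majors and minors are Écalle's. Generalized boundary values along a ray appear in [M1, C], and weighted contraction arguments in [C]. Filtration by length comes from [CNP, KS]. Section 8 combines a reduction familiar from Maillet's theorem [M2] with rank reduction, as used in [R1].

## 2. Singularities and hyperfunctions

### Hyperfunctions on a ray

We use standard facts on hyperfunctions of one variable [H, Ch. IX]. Fix $\theta\in\mathbb R$ and $d=e^{i\theta}\mathbb R_{\ge0}$.

Locally, a hyperfunction on the line through $d$ is a pair $(H^+,H^-)$ of holomorphic functions on the two sides, modulo pairs that glue holomorphically. It represents the jump $H^+-H^-$, and we write it $[H]$. A compactly supported hyperfunction is an analytic functional $\mu$, and is defined by its Cauchy transform
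$$\mathcal C\mu(\xi)=\frac1{2\pi i}\Big\langle\mu_\eta,\frac1{\xi-\eta}\Big\rangle .$$

The hyperfunctions supported in $d$ form a commutative convolution algebra $\mathcal H$. Let $\operatorname{ord}h$ be the distance from $0$ to the support of $h$. Then $\operatorname{ord}(h*h')\ge\operatorname{ord}h+\operatorname{ord}h'$. Write $h\equiv_Rh'$ if $\operatorname{ord}(h-h')\ge R$. Every $h$ is $\equiv_R$ a compactly supported element of $\mathcal H$.

We check identities in $\mathcal H$ by Laplace transform, rotating so that $\theta=0$. For a functional $\nu$ carried by a compact convex subset of $\{\operatorname{Re}\eta\ge0\}$, put $\mathcal L\nu(t)=\langle\nu,e^{-t\eta}\rangle$. As $t\to+\infty$, this is $O(e^{\varepsilon t})$ for every $\varepsilon>0$. Pólya's criterion says that
$$\mathcal L\nu=O(e^{-rt})\ \text{ for all }r<R\iff\mathcal C\nu\text{ extends from }\operatorname{Re}\xi<0\text{ to }\operatorname{Re}\xi<R.\tag{3}$$
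Indeed, $2\pi i\,\mathcal C\nu=-\int_0^\infty e^{t\xi}\mathcal L\nu\,dt$ and $\mathcal L\nu=\oint e^{-t\xi}\mathcal C\nu\,d\xi$.

Write $h\sim_R\phi$ if $\mathcal L\mu-\phi=O(e^{-rt})$ for all $r<R$, where $\mu\equiv_Rh$ has compact support. This relation respects sums and takes convolutions to products. By (3), $h\sim_R0$ if and only if $h\equiv_R0$.

### The algebra $\mathcal A$

A *star* is a set $U=\mathbb C\setminus\bigcup_\sigma[1,\infty)\sigma$, where $\sigma$ runs over a locally finite subset of $\mathbb C$ not containing $0$. Let $\tilde U$ be the preimage of $U\setminus\{0\}$ on the Riemann surface of the logarithm.

A *major* is a holomorphic function $\check f$ on the universal cover of a punctured disc about $0$. Its *minor* is $\hat f(\xi)=\check f(\xi)-\check f(\xi e^{-2\pi i})$. Let $\mathcal A$ be the space of majors whose minor extends to $\tilde U$ for some star $U$, modulo $\mathbb C\{\xi\}$. The operator $p(\partial)$ acts on $\mathcal A$ by multiplying majors by $p(\xi)$.

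A power series $f$ whose Borel transform extends to a star is identified with the class of $(f_0/\xi+\hat f\log\xi)/2\pi i$.

For $f\in\mathcal A$ and $b\in\tilde U$, define a functional carried by $[0,b]$:
$$\langle f_b,\phi\rangle=\int_{ae^{-2\pi i}}^{a}\check f\phi\,d\xi+\int_a^b\hat f\phi\,d\xi .$$
Here $a=\varepsilon b$ is small and the first integral is over a circle. The result is independent of $\varepsilon$.

By Cauchy's formula on a cut annulus, $f_b=[\check f]$ near $0$, for the branch $\arg b-2\pi<\arg\xi<\arg b$. On $(0,b)$ we have $f_b=\hat f$. The germ of $f_b$ at $0$ determines $f$. For a power series, $f_b=f_0\delta+\hat f\,1_{[0,b]}$.

**Lemma 1.** *If $f,g\in\mathcal A$ have star $U$, there is a unique $fg\in\mathcal A$, also with star $U$, such that $f_b*g_b-(fg)_b$ is supported in $[b,2b]$ for all $b\in\tilde U$.*

*Proof.* Put $H_b=\mathcal C(f_b*g_b)$. Take $b,b'$ with $0<\arg b'-\arg b<\pi$ such that the closed triangle $\Delta$ with vertices $0,b,b'$ lies in $U$.

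By Cauchy's theorem, $f_{b'}-f_b$ is integration against $\hat f$ along $[b,b']$, and likewise for $g$. Hence $f_{b'}*g_{b'}-f_b*g_b$ is carried by $[b,b']+\Delta$. Its Cauchy transform $\Psi$ is holomorphic in the open half-plane bounded by the line $bb'$ and containing $0$. In this half-plane, $\Psi=H_{b'}-H_b$ outside $\Delta$.

Inside $\Delta$ put $\hat h=H_{b'}-H_b-\Psi$. Since $H_{b'}-\Psi$ is holomorphic across $(0,b)$, the jump of $H_b$ there is the boundary value of $\hat h$. The same holds for $H_{b'}$ on $(0,b')$.

A holomorphic function is determined by its boundary value on an interval. Applying this to the smaller triangles $0,b,b''$ with $b''\in(b,b')$ gives $f_{b''}*g_{b''}=\hat h$ on $(0,b'')$. So the functions $\hat h$ from the various triangles glue on $\tilde U$, and $f_b*g_b=\hat h$ on $(0,b)$ for every $b$.

Now extend $H_b$ from a cut disc to a major by the rule $\check h(\xi)=\check h(\xi e^{-2\pi i})+\hat h(\xi)$. Replacing $b$ by $b'$ changes $\check h$ by $\Psi\in\mathbb C\{\xi\}$. Its class is therefore independent of $b$, and is the required product. ∎

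Looking at germs at $0$ shows that $\mathcal A$ is a commutative algebra, and that its product extends that of power series. We need two formulas.

First, splitting $f_b=f_a+\hat f1_{[a,b]}$ gives, for $\xi\in(2a,b)$,
$$\widehat{fg}(\xi)=\langle f_a,\hat g(\xi-\cdot)\rangle+\langle g_a,\hat f(\xi-\cdot)\rangle+\int_a^{\xi-a}\hat f(\eta)\hat g(\xi-\eta)\,d\eta.\tag{4}$$

Second, let $f$ be a power series without constant term, and let $H$ be holomorphic on a small disc cut along $d$. For small $b\in d$ and any $a$ in the cut disc,
$$f_b*[H]=\Big[\int_a^\xi\hat f(\xi-\eta)H(\eta)\,d\eta\Big]\quad\text{near }0.\tag{5}$$
To see this, we may take $H=\mathcal C\mu$. Then $\mathcal C(f_b*\mu)=\int_{\xi-b}^\xi\hat f(\xi-\eta)H(\eta)\,d\eta$, and the integral from $\xi-b$ to $a$ is holomorphic at $0$.

### Lateral values

For $f\in\mathcal A$, define $[f]^\pm\in\mathcal H$ to be $[\check f]$ near $0$, and the boundary value of $\hat f$ from the $\pm$ side on $d\setminus\{0\}$. This makes sense because only finitely many cuts meet a bounded set.

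The maps $f\mapsto[f]^\pm$ turn $p(\partial)$ into multiplication by $p(\xi)$. We have $\operatorname{ord}[f]^\pm=0$ for $f\ne0$, and $[f]^+=[f]^-$ on $d\cap U$. Put $Y=[x]^\pm$, the Heaviside function. Then $\operatorname{ord}(Y*h)=\operatorname{ord}h$.

**Lemma 2.** *If $|b|=2R$ and $b$ is on the $\pm$ side of $d$, close enough to $d$, then $[f]^\pm\sim_R\mathcal Lf_b$. Consequently $[fg]^\pm=[f]^\pm*[g]^\pm$.*

*Proof.* We treat the $+$ sign, with $\theta=0$. Take a compactly supported $\mu\equiv_R[f]^+$. Consider the function equal to $\mathcal Cf_b-\mathcal C\mu$ outside the thin wedge between $d$ and the ray through $b$, and to $\mathcal Cf_b-\mathcal C\mu+\hat f$ inside it.

In $\operatorname{Re}\xi<R$, its jumps on both sides of the wedge vanish. Near $0$ and outside the wedge, both Cauchy transforms differ from the same branch of $\check f$ by holomorphic germs. So the function is also holomorphic at $0$, and (3) gives the first claim. The second follows from Lemma 1, since $R$ is arbitrary. ∎

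**Lemma 3.** *Let $w\in x\mathbb C[[x]]^m$ have its Borel transform holomorphic on a star $U$, and let $\Phi$ be holomorphic near $\mathbb D$. Then $\Phi(x,w)\in\mathcal A$, with star $U$. If $|\hat w(\eta)|\le Me^{\tau|\eta|}$ on $[0,\xi]$, with $M\ge1$ and $\tau\ge0$, then*
$$|\widehat{\Phi(x,w)}(\xi)|\le C_{\Phi,M}\,e^{(\tau+(m+1)M/r_0)|\xi|}.\tag{6}$$
*Moreover,*
$$[\Phi(x,w)]^+=\sum_\alpha\frac1{\alpha!}\,[\partial_u^\alpha\Phi(x,w)]^-*\big([w]^+-[w]^-\big)^{*\alpha},\tag{7}$$
*a locally finite sum. The same holds with the signs exchanged.*

*Proof.* A convolution of $k$ factors taken from $\hat x=1$ and the $\hat w_i$ is bounded by $M^k|\xi|^{k-1}e^{\tau|\xi|}/(k-1)!$. With Cauchy's estimates for $\Phi$, this proves the first claim and (6).

Form the same convolution series on the ray through $b$, with $\hat w$ replaced by $0$ beyond $b$. Its sum has exponential growth and is unchanged on $[0,b]$. Its Laplace transform is $\Phi(1/t,\mathcal Lw_b)-\Phi(0)$. Thus, with $b^\pm$ as in Lemma 2,
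$$[\Phi(x,w)]^\pm\sim_R\Phi(1/t,\mathcal Lw_{b^\pm}),$$
and likewise for the derivatives of $\Phi$. The functions $\mathcal Lw_{b^\pm}$ tend to $0$ and their difference is exponentially small. Taylor's formula now gives (7) modulo $\equiv_R$, for every $R$. ∎

## 3. The first sheet and the linearized equation

Let $y$ solve (1). Put $w=Q(\partial)y$ and $S=QP^{-1}$, so that
$$\hat w=S(\xi)\,\widehat{xG(x,w)}.\tag{8}$$

**Automatic Gevrey regularity.** Suppose $\xi S(\xi)$ is holomorphic at $0$. The map $f\mapsto\sum|f_k|t^k/k!$ is submultiplicative for coefficientwise majorization $\ll$. Put $M(t)=\sum|w_k|t^k/k!$. Then (8) gives $tM'\ll\Psi(t,M)$, for a convergent series $\Psi$ with nonnegative coefficients.

Let $c=\partial_M\Psi(0,0)$. Comparing coefficients of $t^k$ for $k\ge c+1$ yields
$$M\ll\pi(t)+\Psi(t,M)-\Psi(0,0)-cM,$$
where $\pi$ is a truncation of $M$. As a series in $(t,M)$, the right side has nonnegative coefficients, and those of $1$ and $M$ vanish. The corresponding equality has a convergent solution by the implicit function theorem, and this solution majorizes $M$. So $y$ is Gevrey-1.

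From now on $y$ is any Gevrey-1 solution. Let $U_0$ be the star cut from the nonzero roots.

**Lemma 4.** *The germ $\hat w$ extends to $U_0$. Under (R), it has exponential growth on every closed sector with vertex $0$ contained in $U_0$.*

*Proof.* Let $Z$ be an open annular sector, relatively compact in $U_0\setminus\{0\}$, that meets the disc of convergence of $\hat w$. Choose $t_0\in(0,1)$ such that $t_0\overline Z$ lies in that disc.

For $\zeta\in Z$, give $L^1[0,1]$ the product $\zeta\int_0^t\phi(t')\psi(t-t')\,dt'$ and the submultiplicative norm $\sup_Z|\zeta|\int_0^1|\phi|e^{-\tau t}dt$. Let $\mathcal G_\zeta(X)$ be the series $xG(x,u)$ evaluated in this algebra, with $x$ replaced by the constant function $1$ and $u$ by $X$.

The function $1$ has norm $O(1/\tau)$. Hence, on the ball $\|X\|\le r_0/2$, both the norm and the Lipschitz constant of $\mathcal G_\zeta$ are $O(1/\tau)$. Also $\mathcal G_\zeta(X)$ is continuous and bounded by $Ce^{\tau t}$. For large $\tau$, the map
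$$X\longmapsto\begin{cases}\hat w(\zeta t),&t\le t_0,\\ S(\zeta t)\,\mathcal G_\zeta(X)(t),&t>t_0,\end{cases}$$
is therefore a contraction of the ball, uniformly in $\zeta$. Its fixed point $X_\zeta$ is holomorphic in $\zeta$, and so is $X_\zeta(1)$. The fixed point does not change when $\tau$ increases.

If $\zeta$ is in the disc of convergence, then $\hat w(\zeta t)$ is a fixed point, and it lies in the ball for large $\tau$. Hence $X_\zeta(1)$ is the radial continuation of $\hat w$ to $Z$.

Under (R), suppose the directions of $\overline Z$ avoid the nonzero roots. Then $S(\zeta t)$ is bounded for $t\ge t_0$, and the argument works on $[0,\infty)$. Uniqueness on bounded intervals gives $\hat w(\zeta t)=X_\zeta(t)=O(e^{\tau t})$. ∎

By Lemmas 3 and 4, $G'=\partial_uG(x,w)$ and $J=xG'$ have entries in $\mathcal A$. For $\omega\in\mathbb C$ define
$$D_\omega v=P(\omega+\partial)v-J\,Q(\omega+\partial)v\qquad(v\in\mathcal A^n),$$
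$$D^-_\omega h=P(\omega+\xi)h-[J]^-*\big(Q(\omega+\xi)h\big)\qquad(h\in\mathcal H^n).$$
For $\eta\in d$, Lemma 2 gives
$$D_\omega^-(\delta_\eta*[v]^-)=\delta_\eta*[D_{\omega+\eta}v]^-.$$

**Lemma 5.** *The operator $D_\omega$ is surjective, and it is injective unless $\omega$ is a root. If $h\in\mathcal H^n$ and $D_\omega^-h$ vanishes near $0$, then $h=[v]^-$ near $0$ for some $v\in\ker D_\omega$.*

*Proof.* Put $K(\xi,\eta)=\hat J(\xi-\eta)Q(\omega+\eta)$. By (5), the equation $D_\omega v=g$ means
$$P(\omega+\xi)\check v(\xi)-\int_a^\xi K(\xi,\eta)\check v(\eta)\,d\eta=\check g(\xi)\tag{9}$$
for some major $\check g$ of $g$. Changing $a$ only changes the choice of $\check g$.

Take a small punctured disc on which $P(\omega+\xi)$ is invertible. Picard iteration gives a unique solution of the Volterra equation (9) on its universal cover. Taking minors,
$$P(\omega+\xi)\hat v(\xi)=\hat g(\xi)+\langle v_a,K(\xi,\cdot)\rangle+\int_a^\xi K(\xi,\eta)\hat v(\eta)\,d\eta.\tag{10}$$

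Let $U$ be the intersection of $U_0$, the star of $g$, and the star cut from the nonzero points $\lambda-\omega$ with $\lambda$ a root. For $b\in\tilde U$, take $a=\varepsilon b$ small. On a thin convex neighbourhood of $[a,b]$, (10) is a regular Volterra equation, with integration along straight segments from $a$. So $\hat v$ extends to $\tilde U$, and $v\in\mathcal A^n$. This proves surjectivity.

If $P(\omega)$ is invertible and $\check g$ is holomorphic at $0$, the solution of (9) is holomorphic at $0$. This proves injectivity.

For the last claim, (5) shows that a defining function of $h$ satisfies (9) on a cut disc, with $\check g$ holomorphic. By uniqueness, it is a branch of the solution just constructed. ∎

## 4. Closure under Stokes jumps

Let $V_L(\omega)$, for $L\ge0$ and $\omega\in\mathbb C$, be the smallest family of linear subspaces of $\mathcal A$ that increases with $L$ and satisfies the following rules.

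* **(V1)** $\Phi(x,w)\in V_0(0)$ for every $\Phi$ holomorphic near $\mathbb D$.
* **(V2)** $V_L(\omega)\,V_{L'}(\omega')\subset V_{L+L'}(\omega+\omega')$.
* **(V3)** If $L\ge\|\omega\|$ and $D_\omega v\in x\,V_L(\omega)^n$, then $Q(\omega+\partial)v\in V_L(\omega)^m$.

To prove a property of all these spaces, it suffices to show that the elements having it form a family satisfying the rules. For example, the injectivity in Lemma 5 gives
$$V_L(\omega)=0\quad\text{unless }\omega\in\Omega_L.\tag{11}$$

**Proposition 6.** *For every $\theta$ and every $f\in V_L(\omega)$,*
$$[f]^+=[f]^-+\sum_{\eta\in d\setminus\{0\}}\delta_\eta*[f^\eta]^-,\qquad f^\eta\in V_{L+|\eta|}(\omega+\eta).\tag{12}$$
*The same holds with the signs exchanged and other coefficients $f^\eta$.*

*Proof.* The two cases are symmetric. Let $\mathcal M_L(\omega)$ be the space of sums $\sum_{\eta\in d}\delta_\eta*[f^\eta]^-$ with $f^\eta\in V_{L+|\eta|}(\omega+\eta)$. These sums are locally finite by (11).

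The order of such a sum is the least $|\eta|$ with $f^\eta\ne0$, so its coefficients are unique. It follows that a hyperfunction which is $\equiv_R$ an element of $\mathcal M_L(\omega)$ for every $R$ belongs to $\mathcal M_L(\omega)$. By (V2),
$$\mathcal M_L(\omega)*\mathcal M_{L'}(\omega')\subset\mathcal M_{L+L'}(\omega+\omega').\tag{13}$$
Since $[f]^+=[f]^-$ near $0$, it suffices to show that $[f]^+\in\mathcal M_L(\omega)$.

**Claim.** Suppose $L\ge|\omega|$, $L+\operatorname{ord}h\ge\rho$, and $D_\omega^-h\equiv_RY*\chi$ with $\chi\in\mathcal M_L(\omega)^n$. Then $Q(\omega+\xi)h$ is $\equiv_R$ an element of $\mathcal M_L(\omega)^m$.

To prove this, note that $L+|\eta|\ge\|\omega+\eta\|$ whenever $|\eta|\ge\operatorname{ord}h$. So (V3) is available at $(L+|\eta|,\omega+\eta)$ for those $\eta$.

Each of the finitely many nonzero terms $\delta_\eta*[g^\eta]^-$ of $\chi$ with $|\eta|<R$ has $|\eta|\ge\operatorname{ord}h$. For each one, solve $D_{\omega+\eta}v=xg^\eta$ and subtract $\delta_\eta*[v]^-$ from $h$. By (V3), this reduces the claim to the case $\chi=0$.

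If now $\operatorname{ord}h<R$, write $h=\delta_\eta*h'$ with $\operatorname{ord}h'=0$. Then $D^-_{\omega+\eta}h'$ vanishes near $0$. By Lemma 5, $h'=[v]^-$ near $0$ with $0\ne v\in\ker D_{\omega+\eta}$, so $\omega+\eta$ is a root. Rule (V3) applies to $v$, and subtracting $\delta_\eta*[v]^-$ strictly increases $\operatorname{ord}h$. A bounded set contains finitely many roots, so the process stops. This proves the claim.

We now check the three rules.

*Rule (V1).* Put $h=[y]^+-[y]^-$ and $u=Q(\xi)h=[w]^+-[w]^-$. Both have order $\ge\rho$ by Lemma 4. Equations (1) and (7) give
$$D_0^-h=Y*\sum_{|\alpha|\ge2}\frac1{\alpha!}[\partial_u^\alpha G(x,w)]^-*u^{*\alpha}.\tag{14}$$
Suppose $u\equiv_Ru'\in\mathcal M_0(0)^m$ with $R\ge\rho$. This holds for $R=\rho$, with $u'=0$. Then $u^{*\alpha}\equiv_{R+\rho}u'^{*\alpha}$ for $|\alpha|\ge2$. By (13) and the claim, the supposition holds with $R+\rho$ in place of $R$. Hence $u\in\mathcal M_0(0)^m$. Formula (7) then gives $[\Phi(x,w)]^+\in\mathcal M_0(0)$.

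*Rule (V2).* Use Lemma 2 and (13).

*Rule (V3).* Let $D_\omega v=xg$, with $[g]^+\in\mathcal M_L(\omega)^n$ and $L\ge\|\omega\|$. Put $h=[v]^+$ and $u=Q(\omega+\xi)h$. Then
$$D_\omega^-h=Y*\Big([g]^++\big([G']^+-[G']^-\big)*u\Big).$$
The entries of $[G']^+-[G']^-$ lie in $\mathcal M_0(0)$ and have order $\ge\rho$. So if $u$ is $\equiv_R$ an element of $\mathcal M_L(\omega)^m$, the claim gives the same for $R+\rho$. Starting from $R=0$, we obtain $u\in\mathcal M_L(\omega)^m$. ∎

## 5. Analytic continuation: proof of Theorem 2(a)

Let $f\in V_L(\omega)$ and $c\in d\setminus\{0\}$. Write $\hat f^\pm$ for the minor on the $\pm$ side of $d$. Near $c$, identity (12) says exactly that the two functions
$$\hat f^+(\xi)-\check f^c(\xi-c),\qquad \hat f^-(\xi)+\sum_{\eta\in(0,c)}(\hat f^\eta)^-(\xi-\eta)-\check f^c(\xi-c)$$
glue holomorphically. With the symmetric identity, this gives two facts.

**(i)** Each of $\hat f^\pm(c+\xi)$ is a branch of a major of an element of $V_{L+|c|}(\omega+c)$.

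**(ii)** If that space is zero, both $\hat f^\pm$ extend holomorphically through $c$. Each then equals the other plus a finite sum of functions $\hat f^\eta(\xi-\eta)$, $\eta\in(0,c)$, taken on that other side.

A *term at $\zeta$ of length $\le\ell$*, with *vertex* $\omega\ne\zeta$, is a function $\hat f^\pm(\xi-\omega)$ near $\zeta$, where
$$f\in V_L(\omega),\qquad L+|\zeta-\omega|\le\ell,$$
and any determination of $\arg(\zeta-\omega)$ is allowed. If $\zeta\notin\Omega_\ell$, such a term is a holomorphic germ, by (11) and (ii).

**Lemma 7.** *Put $\ell'=\ell+|\zeta'-\zeta|$, and suppose $[\zeta,\zeta')$ avoids $\Omega_{\ell'}$. A term at $\zeta$ of length $\le\ell$ continues along $[\zeta,\zeta')$. Near $\zeta'$ it is a finite sum of terms at $\zeta'$ of length $\le\ell'$ and of minors $\hat f(\xi-\zeta')$ with $f\in V_{\ell'}(\zeta')$.*

*Proof.* Put $E=\Omega_{\ell'}$. After a finite subdivision, we may assume that no line through two points of $E$ crosses the open segment transversally. By the triangle inequality, $L+|\xi-\omega|\le\ell'$ on the segment. So (ii) applies at every point of $[\zeta,\zeta')$.

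If the vertex $\omega$ is on the line through $\zeta$ and $\zeta'$, then $\hat f^\pm(\xi-\omega)$ is itself the continuation.

Otherwise, use (ii) at $\zeta$ to write the term as a finite sum of terms taken on the side facing the segment. Their vertices lie in $[\omega,\zeta)\cap E$, and their lengths are still $\le\ell$.

Consider one of them, with vertex $\omega'$. For $\xi\in(\zeta,\zeta')$, the interval $(\omega',\xi)$ contains no point of $E$. So the sum in (ii) is empty, and the two lateral values agree at $\xi$. The minor therefore continues along the whole segment, and it arrives at $\zeta'$ as a term. ∎

Near $0$, each component of $\hat y$ is a term with vertex $0$. Lemma 7 thus proves (a) for polygonal paths. It also shows that every branch is a finite sum of terms.

The germ at the end $\zeta$ of a polygon of length $\ell<L$ continues along all radii. It is therefore holomorphic on the disc about $\zeta$ of radius $\min(L-\ell,\operatorname{dist}(\zeta,\Omega_L))$. So a general path can be replaced by a fine inscribed polygon. This proves (a).

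A minor is a difference of two determinations of a major. Hence (i) and Lemma 7 also give:

**(iii)** On a path as in Theorem 2(c), each component of $\hat y(\omega+\xi)$ is a finite sum of determinations of majors of elements of $V_L(\omega)$.

## 6. Growth: proof of Theorem 2(b)

Assume (R). We must show that only finitely many terms arise along a half-line, and then estimate them.

**A second filtration.** Define $W_k(\omega)$, for integers $k\ge0$, by the rules (V1)–(V3) with $k$ in place of $L$, and with the condition $L\ge\|\omega\|$ replaced by $k\ge1$. Let $E_k$ be the finite set of sums of at most $k$ roots. Checking the rules gives
$$V_L(\omega)\subset W_{\lfloor L/\rho\rfloor}(\omega),\qquad W_k(\omega)=0\ \text{ unless }\omega\in E_k .$$

If $d\subset U_0$ and $f\in W_k(\omega)$, then (12) holds with
$$f^\eta\in W_k(\omega+\eta).\tag{15}$$
To see this, repeat the proof of Proposition 6, defining $\mathcal M_k(\omega)$ by coefficients in $W_k(\omega+\eta)$. The claim there holds whenever $k\ge1$. The step for (V1) is trivial, because $[\Phi(x,w)]^+=[\Phi(x,w)]^-$. The other steps are unchanged.

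We may assume that $I$ lies in an open arc $I'$ of length $<\pi$ whose closure contains no argument of a nonzero root. Let $\Theta_k$ be the finite set of arguments of nonzero differences of points of $E_k$.

**Lemma 8.** *There is $\tau_*$, independent of $k$ and $\omega$, with the following property. The minor of any $f\in W_k(\omega)$ extends along all rays with direction in $I'\setminus\Theta_k$. For every $\tau>\tau_*$, it is $O(e^{\tau|\xi|})$ at infinity, locally uniformly in the direction.*

*Proof.* By Lemma 4 and (6), all elements in (V1) are $O(e^{\tau_1|\xi|})$ on the sector $\overline{I'}$, with a common $\tau_1$. Let $|\hat J|\le M_1e^{\tau_1|\xi|}$ there, and let $|S|\le M_2$ near infinity. Put $\tau_*=\tau_1+M_1M_2$.

Formula (4) shows that products preserve the property.

For (V3), let $D_\omega v=xg$. The star found in the proof of Lemma 5 gives the continuation. Put $u=Q(\omega+\xi)\hat v$. On a ray, parametrized by $r=|\xi|$, equation (10) gives for large $r$
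$$|u(r)|\le Ce^{\tau r}+M_1M_2\int_{|a|}^re^{\tau_1(r-r')}|u(r')|\,dr'.$$
After enlarging $C$, this holds for all $r\ge|a|$, locally uniformly in the direction. Since $\tau>\tau_*$, Gronwall's lemma gives $u=O(e^{\tau r})$. ∎

Let $\varphi$ be a germ at $\zeta$ as in (b). It is a finite sum of terms of length $\le\ell$, with $\zeta\notin\Omega_{\ell+\varepsilon}$ for some $\varepsilon>0$. (For the initial germ at $0$, Lemma 4 suffices.)

Put $\zeta_\theta=\zeta+re^{i\theta}$. Fix $r$ so large that, for every $\theta\in I$, the convex cone
$$C_\theta=\{\omega:\ \arg(\zeta_\theta-\omega)\in I'\}$$
contains the vertices of these terms. Put $k=\lfloor(\ell+r)/\rho\rfloor$, so that $\Omega_{\ell+r}\subset E_k$. Exclude the finitely many $\theta$ that lie in $\Theta_k$ or point from $\zeta$ to a point of $E_k\setminus\{\zeta\}$.

Lemma 7, applied to a short first step and then to the rest of the segment, continues $\varphi$ to $\zeta_\theta$. Each new vertex lies between an old vertex and a point of $[\zeta,\zeta_\theta)$. So all vertices stay in $C_\theta$, and all the elements $f$ that occur lie in spaces $W_k(\omega)$.

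Beyond $\zeta_\theta$, the direction from any vertex to the current point stays in $I'$. Hence (15) applies, and the proof of Lemma 7 works with $W_k$ and the *fixed* finite set $E=E_k$.

The half-line crosses the lines through pairs of points of $E_k$ only finitely often. After the last crossing, $\varphi$ is a fixed finite sum $\sum\hat f_i(\xi-\omega_i)$ with $f_i\in W_k(\omega_i)$. Since $\theta\notin\Theta_k$, Lemma 8 proves (b), with $\tau=\tau_*+1$. ∎

## 7. Singularities: proof of Theorem 2(c) and (d)

Assume (S). Call a function *Nilsson* if it is a finite sum of functions $\xi^{\beta-1}(\log\xi)^jh(\xi)$ with $h$ holomorphic at $0$. Let $\mathcal N\subset\mathcal A$ consist of the elements with Nilsson majors.

We use the classical formal model ([E]; see also [S, §3]). The space $\mathcal N$ is a subalgebra, and (2) is an injective algebra homomorphism from $\mathcal N$ to formal series in the $x^\beta\log^jx$, commuting with the operators $p(\partial)$. Here (2) is Hankel's formula. Multiplicativity reduces, after multiplying by a power of $x$, to Euler's beta integral.

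**Lemma 9.** *If $D_\omega v\in\mathcal N^n$, then $v\in\mathcal N^n$.*

*Proof.* We turn (9) into a Fuchsian equation. Let $\mathcal B$ be the Banach space of bounded holomorphic $\mathbb C^n$-valued functions on a small disc, and let $e_\xi$ be evaluation at $\xi$. Put
$$X(\xi)=\int_a^\xi K(\cdot,\eta)\check v(\eta)\,d\eta\in\mathcal B.$$
Then $\check v=P(\omega+\xi)^{-1}(e_\xi X+\check g)$, and
$$\xi X'=A(\xi)X+\psi(\xi),\qquad A(\xi)=K(\cdot,\xi)\,\xi P(\omega+\xi)^{-1}e_\xi .$$
Here $\psi$ is Nilsson, and $A$ is holomorphic by (S).

The operator $A_0=A(0)$ has finite rank. So $\mathcal B$ is a finite direct sum of closed subspaces $\mathcal B_\beta$ on which $A_0-\beta$ is nilpotent. Levelt's classical reduction therefore applies, as follows.

Seek $H=1+\sum_{k\ge1}H_k\xi^k$ and $C=A_0+\sum_{k\ge1}C_k\xi^k$ with $\xi H'=AH-HC$. At order $k$, this prescribes $(k-\operatorname{ad}A_0)H_k+C_k$ in terms of lower coefficients. On $\operatorname{Hom}(\mathcal B_\beta,\mathcal B_{\beta'})$, the operator $k-\operatorname{ad}A_0$ is invertible unless $\beta'=\beta+k$. So we can solve with $C_k\mathcal B_\beta\subset\mathcal B_{\beta+k}$. For large $k$ we have $C_k=0$ and the inverse is $O(1/k)$. Hence $H$ converges, by a geometric majorant.

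Let $A_s$ act on $\mathcal B_\beta$ as $\beta$. Then $N=C(1)-A_s$ is nilpotent, and $H(\xi)\xi^{A_s}\xi^N$ is a fundamental solution. By variation of constants, $X$ is Nilsson. So is $\check v$. ∎

**Proof of (c).** By (iii), it suffices to show that $V_L(\omega)\subset\mathcal N$, with formal exponents in $\Sigma_L(\omega)+\mathbb Z_{\ge0}$. This is clear for (V1) and is preserved by (V2).

For (V3), let $D_\omega v=xg$, where $g$ has the property. By Lemma 9, $v\in\mathcal N^n$. In one class of exponents modulo $\mathbb Z$, write the part of $v$ as
$$x^\beta v_0(\log x)+x^{\beta+1}v_1(\log x)+\cdots,\qquad v_0\ne0 .$$
Suppose $\beta\notin\Sigma_L(\omega)+\mathbb Z_{\ge0}$. Then $xg$ has no term of exponent $\beta$ or $\beta+1$. Therefore
$$P(\omega)v_0=0,\qquad P(\omega)v_1+P'(\omega)(\beta v_0+v_0')=\partial_uG(0,0)Q(\omega)v_0 .$$
In particular, $\omega$ is a root.

Let $R_\omega=\operatorname{Res}_\omega P^{-1}$. Expanding $P^{-1}P=1$ shows that $R_\omega P(\omega)=0$ and that $R_\omega P'(\omega)$ is the identity on $\ker P(\omega)$. Applying $R_\omega$ to the second equation gives $\beta v_0+v_0'=B_\omega v_0$.

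So the leading coefficient of the polynomial $v_0$ is an eigenvector of $B_\omega$ with eigenvalue $\beta$. Since $L\ge\|\omega\|$, this puts $\beta$ in $\Sigma_L(\omega)$, a contradiction. Finally, $Q(\omega+\partial)$ does not lower exponents. ∎

**Proof of (d).** Apply (12) to $y$. By the gluing statement at the start of §5, the coefficient $y^\omega$ has major $\hat y^+(\omega+\xi)$. Its formal model is thus $y_\omega$.

By (11), it vanishes unless $\omega\in\Omega_{|\omega|}$. This forces $\omega$ to be a sum of roots on $d$. Comparing coefficients in (14) shows that $y+\sum e^{-\omega/x}y_\omega$ solves (1).

For $f\in V_L(\omega)$, the lateral sum $\mathcal S^\pm f$ is the limit of $\langle f_b,e^{-\eta/x}\rangle$ as $b\to\infty$ on a ray slightly to the $\pm$ side of $d$. It exists by Lemma 8. It differs from its truncation at $|b|=2R$ by $O(e^{-R/|x|})$. Lemma 2 therefore gives $[f]^\pm\sim_R\mathcal S^\pm f$, with $t=1/|x|$. Applying this to (12) proves the formula. ∎

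**Remark (the linear case).** Let $G$ be affine in $u$, and assume (R) and (S). Restrict (V1) to functions of $x$ alone. Since $D_0y=xG(x,0)$, we have $y\in W_1(0)^n$, and (15) now holds in every direction. Thus only sums with at most one summand occur in (a), (c) and (d).

Moreover, (8) is then a Volterra equation with an entire kernel of exponential type. Gronwall's lemma along paths gives exponential growth with no exceptional direction. This recovers the summable-resurgence theorem of [LR] and the power-logarithm form of their singularities. Their connection-to-Stokes formula is the leading term of (2). We do not extend their explicit bounds on the powers of the logarithm.

## 8. Proof of Theorem 1

We reduce the equation to the form (1).

**A nonzero linearization.** If all derivatives $\partial_u^\alpha F$ vanished at $(s,Ty)$, Taylor's formula would give $F=0$. Replacing $F$ by a suitable derivative, we may assume that $F(s,Ty)=0$ and that some $\partial_{u_i}F(s,Ty)$ is nonzero.

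The $T_i$ remain linearly independent over formal Laurent series. Hence
$$\sum_i\partial_{u_i}F(s,Ty)\,T_i=\sum_ja_j(s)\,p_j(\partial)\ne0 .$$
Here the $p_j$ form a finite list of distinct functions $\xi^ke^{c\xi}$. We take the list to contain $1$ and all those occurring in the $T_i$, and to be closed under lowering $k$.

Let $\nu$ be the least valuation of the $a_j$, and let $a_{j,\nu}$ be the coefficient of $s^\nu$ in $a_j$. The $p_j$ are linearly independent, so
$$p=\sum_ja_{j,\nu}\,p_j\not\equiv0 .$$

**Removing an initial part.** For any exponent $\gamma$, Leibniz's rule gives
$$p_j(\partial)\,x^\gamma=x^\gamma\Big(p_j(\partial)+x\sum_ib_{ji}(x)\,p_i(\partial)\Big),\qquad b_{ji}\in\mathbb C\{x\}.\tag{16}$$
Write $y=y^*+x^Nv$, with $y^*$ a polynomial in $s$ and $v\in x\mathbb C[[s]]$. By (16), $T_i(x^Nv)$ is $x^N$ times a linear form in the $p_j(\partial)v$. Its coefficients have poles of order at most some $C$ independent of $N$.

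Take $N$ large, and expand the equation in the quantities $p_j(\partial)v$. The terms of degree at least two are divisible by $x^{2N}s^{-2C}$. The coefficient of $p_j(\partial)v$ is $x^Ns^\nu(a_{j,\nu}+O(s))$. Dividing by $x^Ns^\nu$, we obtain
$$\sum_je_j(s)\,p_j(\partial)v=x\,G_0\big(s,(p_j(\partial)v)_j\big),$$
where $G_0$ is convergent and the $e_j$ are polynomials of degree $<q$ with $e_j(0)=a_{j,\nu}$. The term independent of $v$ is indeed $O(x)$, because all other terms are $O(x)$ on the solution $v$.

**Rank reduction.** Write $v=\sum_{r<q}s^rv_r(x)$, with $v_r\in x\mathbb C[[x]]$. Use (16) with $\gamma=r/q$, and compare components along $1,s,\dots,s^{q-1}$. This gives a system (1) for $(v_0,\dots,v_{q-1})$, in which $P$ is triangular with every diagonal entry equal to $p$. Thus $\det P=p^q\not\equiv0$.

The $v_r$ are Gevrey-1, so they are resurgent by Theorem 2(a). Each $\hat y_r$ is a polynomial plus an $N$-fold primitive of $\hat v_r$, and so continues along the same paths. ∎
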